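\documentclass[11pt]{article}

\usepackage{amsmath, amssymb, amsthm, url}
\usepackage{enumerate}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\rank}{rank}

\makeatletter
\def\blfootnote{\xdef\@thefnmark{}\@footnotetext}
\makeatother

\begin{document}

\title{Constant Margin and Unbounded Sign-Rank via Indiscernibles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\blfootnote{2020 \emph{Mathematics Subject Classification:} 68Q11, 03C64, 05D10}
\blfootnote{\emph{Key Words and Phrases:} sign-rank, margin, Ramsey theory, indiscernibles, o-minimality}

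\begin{abstract}
An $m \times m$ sign matrix of margin $\gamma$ has sign-rank $O(\gamma^{-2}\log m)$, and Linial, Mendelson, Schechtman and Shraibman asked whether the dependence on $m$ is needed. Hatami, Hosseini and Meng showed that it is needed for partial matrices. We settle the problem for total matrices: sign-rank is not bounded by any function of the margin. Our example records whether two $n \times n$ matrices over $\F_2$ differ by a matrix of rank at most one. Its margin is at least $1/11$, and its sign-rank tends to infinity. Hence a total function can have constant randomized communication complexity while its unbounded-error complexity is not constant. More generally, no single formula of an o-minimal structure represents these matrices for all $n$, and the same is true of addition in $\F_p^n$. Lastly, we answer a question of Halevi, Kaplan and Shelah by giving a graph with a stable edge relation which is not an induced subgraph of any stable graph.
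\end{abstract}

\section{Introduction}

By a \emph{sign matrix} we mean a finite matrix with all entries in $\{-1, 1\}$. If some entries may be undefined, we speak of a \emph{partial} sign matrix, and for emphasis we call the ordinary ones \emph{total}. We write $[n]$ for $\{0, \ldots, n-1\}$, and $p$ is always a prime.

A \emph{realization} of a sign matrix $R$ in $\R^d$ consists of unit vectors $a_i, b_j \in \R^d$ with $R_{ij} \langle a_i, b_j \rangle > 0$ for all $i, j$. The \emph{sign-rank} of $R$ is the least $d$ for which there is a realization. The \emph{margin} of $R$ is the supremum of $\min_{i,j} |\langle a_i, b_j \rangle|$ over realizations in all dimensions. For partial matrices, only the defined entries are taken into account. Random projection gives the following relation between the two quantities; see \cite{AV, BES}.

\begin{theorem}\label{Projection}
An $m \times m$ sign matrix of margin $\gamma$, with $m \geq 2$, has sign-rank $O(\gamma^{-2} \log m)$.
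\end{theorem}

Can the sign-rank be bounded in terms of the margin alone? This question goes back to Linial, Mendelson, Schechtman and Shraibman \cite{LMSS}. In communication complexity, it asks whether constant bounded-error cost (with public coins) implies constant unbounded-error cost (with private coins), that is, whether $\mathsf{BPP}_0 \subseteq \mathsf{UPP}_0$; see the survey \cite{HH}. Using the Borsuk--Ulam theorem, Hatami, Hosseini and Meng \cite{HHM} dealt with partial matrices:

\begin{theorem}\label{Partial}
For every $0 < \gamma < 1$ there are partial sign matrices of margin at least $\gamma$ and arbitrarily large sign-rank.
\end{theorem}

This does not decide the total case, since filling in the undefined entries can destroy the margin. Hatami, Hatami, Pires, Tao and Zhao \cite{HHPTZ} showed that the standard lower bound methods for sign-rank cannot decide it either, and they proposed the adjacency matrix of the hypercube as a counterexample. However, G\"o\"os, Harms, Imbach and Sokolov \cite{GHIS} proved that this matrix has bounded sign-rank, as does the $k$-Hamming distance matrix for each fixed $k$. To our knowledge the total case has remained open.

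We use rank distance in place of Hamming distance. Let $R_n$ be the sign matrix with rows and columns indexed by $\F_2^{n \times n}$, in which the $(A, B)$ entry is $1$ if and only if $\rank(A - B) \leq 1$. It is known that such rank problems have constant-cost randomized protocols (see \cite{SS}), and the corresponding bound on the margin is easy:

\begin{theorem}\label{Margin}
For every $n$, the margin of $R_n$ is at least $1/11$.
\end{theorem}
\begin{proof}
Let $h(A)$ be the unit vector with coordinates $2^{-n}(-1)^{x^T A y}$, for $x, y \in \F_2^n$. If $\rank(A - B) = r$, then summing first over $x$ gives $\langle h(A), h(B) \rangle = \Pr_y[(A-B)y = 0] = 2^{-r}$. The vectors
\[
a_A = \sqrt{8/11}\,\bigl(h(A), \sqrt{3/8}\bigr), \qquad b_B = \sqrt{8/11}\,\bigl(h(B), -\sqrt{3/8}\bigr)
\]
have length $1$, and their inner product is $(8 \cdot 2^{-r} - 3)/11$. This is at least $1/11$ when $r \leq 1$, and at most $-1/11$ when $r \geq 2$.
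\end{proof}

Our main result is the following.

\begin{theorem}\label{Main}
The sign-rank of $R_n$ tends to infinity with $n$. Thus the sign-rank of a total sign matrix is not bounded by any function of its margin.
\end{theorem}

The strategy is taken from the work of Gasarch and Ulrich \cite{GU} on distinct volume subsets. They first pass to a set of points which is indiscernible relative to an equivalence relation. Indiscernibility then copies any one unwanted coincidence into a strictly descending chain of varieties, which Hilbert's basis theorem forbids. We argue in this way twice. Our indiscernibles are indexed by words, and finiteness of VC dimension takes the place of the basis theorem.

In Section~\ref{Tools}, we recall the Graham--Rothschild theorem, which supplies the indiscernibles, and we record a version of cylindrical decomposition. Its cells are linearly ordered, and the initial segments have bounded complexity no matter how many sets are being decomposed.

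In Section~\ref{Ordering}, we prove the main technical result, Theorem~\ref{OrderedQuotients}. Suppose we have some equivalence relations on a finite set $U$, and for large $N$ the classes of the induced relations on $U^N$ are cut out by sets of bounded complexity. Then each quotient of $U$ has a linear order whose initial segments are also cut out by sets of bounded complexity.

In Section~\ref{RankSection}, we show that the quotients of $\F_p^k$ by its one-dimensional subspaces have no such orders when $k$ is large. This gives Theorem~\ref{Main}, along with its analogue for every o-minimal structure (Theorem~\ref{RankOne}). The same method applies to addition in $\F_p^n$ (Theorem~\ref{Addition}). We do not obtain a useful rate of growth.

In Section~\ref{NIPSection}, we note that the matrices $R_n$ can be represented in a stable structure, and we give a related family which cannot be represented in any NIP structure. This answers a question of Halevi, Kaplan and Shelah \cite{HKS}.

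\section{Some background on words and o-minimality}\label{Tools}

Let $U$ be a finite nonempty alphabet. An \emph{$m$-parameter word of length $N$} over $U$ is a string $W$ of length $N$, made of letters from $U$ and variables $\lambda_0, \ldots, \lambda_{m-1}$, in which every variable occurs and the first occurrences are in increasing order. Substituting letters for the variables gives a map $W: U^m \to U^N$. If $Q$ is a $t$-parameter word of length $m$, then substituting the entries of $Q$ for the variables of $W$ gives a $t$-parameter word $W \circ Q$ of length $N$.

The following is due to Graham and Rothschild \cite{GR}.

\begin{theorem}\label{GR}
Suppose $U$ is a finite nonempty alphabet, $1 \leq t \leq m$, and $r \geq 1$. Then there is $N \geq m$ with the following property. For every $r$-coloring of the $t$-parameter words of length $N$ over $U$, there is an $m$-parameter word $W$ of length $N$ such that the words $W \circ Q$, for $Q$ a $t$-parameter word of length $m$, all have the same color.
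\end{theorem}

We call such a $W$ \emph{indiscernible} for the coloring. When $U = \F_p$, the \emph{$j$th block} of $W$ is the vector $w_j \in \F_p^N$ which is $1$ at the occurrences of $\lambda_j$ and $0$ elsewhere. The blocks are linearly independent, and $W(x) = W(0) + \sum_j x_j w_j$.

A family of sets $\cF$ \emph{shatters} a set $Y$ if every subset of $Y$ has the form $X \cap Y$ with $X \in \cF$. The \emph{VC dimension} of $\cF$ is the supremum of the sizes of the finite sets that it shatters. Given a map $a$ into the ground set of $\cF$, we say that the sets $a^{-1}(X)$, for $X \in \cF$, are \emph{cut out by $\cF$ along $a$}. If these sets shatter $Y$, then $a$ is injective on $Y$ and $\cF$ shatters $a(Y)$. So their VC dimension is at most that of $\cF$.

Suppose $M$ is an infinite structure; formulas may have parameters. A \emph{definable family} in $M^d$ is the collection of the sets $\{x \in M^d : M \models \phi(x, b)\}$, where $\phi(x, y)$ is a fixed formula and $b$ varies. A finite union of definable families is contained in a single one, since extra parameters can be used to select a formula. The structure $M$ is \emph{o-minimal} if it expands a dense linear order without endpoints, and every definable subset of $M$ is a finite union of points and intervals. For Theorem~\ref{Main} we only need $M = (\R, <, +, \cdot)$, where the definable sets are the semialgebraic sets. We use two standard facts; see Chapters 3 and 5 of \cite{vdD}.

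\begin{theorem}\label{OminFacts}
Suppose $M$ is o-minimal.
\begin{enumerate}[(1)]
\item For every definable family of subsets of $M$, there is a finite bound on the number of boundary points of its members.
\item Every definable family in $M^d$ has finite VC dimension.
\end{enumerate}
\end{theorem}

The next lemma comes from the usual construction of a cylindrical decomposition, carried out uniformly as in \cite{Basu}. We include the proof because we need to keep track of the order of the cells. The \emph{sublevel sets} of a function $\rho: Y \to \omega$ are the sets $\{y \in Y : \rho(y) \leq t\}$, for $t \in \mathbb{Z}$.

\begin{lemma}\label{Cells}
Suppose $M$ is o-minimal and $\cF$ is a definable family in $M^d$. Then there are a definable family $\cC$ in $M^d$ and a function $K: \omega \to \omega$ such that, whenever $\cS \subseteq \cF$ and $1 \leq |\cS| \leq s$, there is some $\rho: M^d \to [K(s)]$ satisfying:
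\begin{enumerate}[(a)]
\item every member of $\cS$ is a union of fibers of $\rho$;
\item every sublevel set of $\rho$ belongs to $\cC$.
\end{enumerate}
\end{lemma}
\begin{proof}
We use induction on $d$. For $d = 0$, take $\rho = 0$ and $\cC = \{\emptyset, M^0\}$.

Suppose $d \geq 1$, and write $X_b$ for the member of $\cF$ with parameter $b$. For $x \in M^{d-1}$, let $X_{b,x} = \{y \in M : (x, y) \in X_b\}$. By Theorem~\ref{OminFacts}(1), there are $r \geq 1$ and definable functions $f_i(x, b)$, for $i < r$, whose values include all the boundary points of $X_{b,x}$. (Let $f_i$ be the $i$th boundary point if it exists, and a fixed element of $M$ otherwise.) Let $\cF'$ be a definable family in $M^{d-1}$ which contains, for all $i, j < r$ and all $b, b'$, the sets defined by the following conditions on $x$:
\begin{itemize}
\item $f_i(x, b) < f_j(x, b')$;
\item $f_i(x, b) \in X_{b,x}$;
\item $X_{b,x}$ contains a nonempty open interval with left endpoint $f_i(x, b)$;
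\item $X_{b,x}$ contains a nonempty open interval with right endpoint $f_i(x, b)$.
\end{itemize}
Let $\cC'$ and $K'$ be given by the inductive hypothesis for $\cF'$.

Now let $\cS = \{X_b : b \in B\}$, where $1 \leq |B| \leq s$. At most $r^2s^2 + 3rs$ of the sets listed above have $b, b' \in B$. Choose $\rho'$ for this subfamily of $\cF'$, and let $P$ be a nonempty fiber of $\rho'$. Any two of the functions $f_i(\cdot, b)$, with $i < r$ and $b \in B$, compare in the same way at all points of $P$. So they divide $P \times M$ into at most $2rs+1$ pieces: their graphs, the bands between consecutive graphs, and the two unbounded bands.

Fix $b \in B$. For $x \in P$, the set $X_{b,x}$ is a union of some of the points $f_i(x, b)$ and some of the open intervals into which these points divide $M$. By the last three conditions, which points and intervals are used does not depend on $x \in P$. Thus $X_b \cap (P \times M)$ is a union of pieces.

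Number all the pieces, over all $P$, first according to the value of $\rho'$ and then from bottom to top. Let $\rho$ send each point to the number of its piece. Then (a) holds, and we can take $K(s) = (2rs+1) K'(r^2s^2 + 3rs)$. Every sublevel set of $\rho$ has one of the forms
\begin{gather*}
I \times M, \qquad (I \times M) \cup \{(x, y) : x \in I',\ y < f_i(x, b)\}, \\
(I \times M) \cup \{(x, y) : x \in I',\ y \leq f_i(x, b)\},
\end{gather*}
where $I$ and $I'$ are sublevel sets of $\rho'$. As $I, I'$ range over $\cC'$ and $i, b$ range over all their possible values, these sets lie in one definable family $\cC$. This family does not depend on $\cS$ or $s$, so (b) holds.
\end{proof}

\section{Getting Ordered Quotients}\label{Ordering}

Given an equivalence relation $E$ on $U$, let $E^N$ be the equivalence relation on $U^N$ which holds of $x, x'$ when $x_j \mathrel{E} x'_j$ for all $j < N$.

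Suppose $U^N$ is mapped into $M^d$ so that each $E^N$-class is cut out by $\cF$. We would like to order the classes using the order on the cells in Lemma~\ref{Cells}. The difficulty is that one class may be split among several cells. We will see that indiscernibility prevents this, since one split would be repeated independently in every coordinate. It is important that the family $\cC$ below is fixed before $U$ and $\cE$ are chosen.

\begin{theorem}\label{OrderedQuotients}
Suppose $M$ is o-minimal, $\cF$ is a definable family in $M^d$, and $\cC$ is as in Lemma~\ref{Cells}. Let $U$ be a finite nonempty set and let $\cE$ be a set of equivalence relations on $U$. Then there is $N \geq 2$ such that the following holds.

Suppose $a: U^N \to M^d$, and for each $E \in \cE$, every $E^N$-class is cut out by $\cF$ along $a$. Then there are a $1$-parameter word $L$ of length $N$ over $U$ and functions $\nu_E: U \to \omega$, for $E \in \cE$, such that:
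\begin{enumerate}[(i)]
\item $\nu_E(c) = \nu_E(c')$ if and only if $c \mathrel{E} c'$;
\item every sublevel set of $\nu_E$ is cut out by $\cC$ along $a \circ L$.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $D$ be the VC dimension of $\cC$, which is finite by Theorem~\ref{OminFacts}(2). Let $K$ be as in Lemma~\ref{Cells}. Choose $N$ by Theorem~\ref{GR} for the alphabet $U$, with $t = 1$, $m = 2^{D+1}$ and $r = K(|U|)^{|\cE| \cdot |U|}$.

Suppose $a$ is given. For each set $Z \subseteq U^N$ which is an $E^N$-class for some $E \in \cE$, fix $X_Z \in \cF$ with $a^{-1}(X_Z) = Z$. For each $\cS \subseteq \cF$ with $1 \leq |\cS| \leq |U|$, fix $\rho_{\cS}: M^d \to [K(|U|)]$ as in Lemma~\ref{Cells}. Given $E \in \cE$ and a $1$-parameter word $L$ of length $N$, put
\[
\cS(E, L) = \{X_Z : Z \mbox{ is the $E^N$-class of } L(c) \mbox{ for some } c \in U\},
\]
and define $\nu_{E, L}: U \to [K(|U|)]$ by $\nu_{E, L}(c) = \rho_{\cS(E, L)}(a(L(c)))$.

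Color $L$ by the tuple $(\nu_{E, L} : E \in \cE)$. There are at most $r$ colors, so there is an indiscernible $m$-parameter word $W$. Let $(\nu_E : E \in \cE)$ be the common color of the words $W \circ Q$, and let $L$ be any one of these words. Then (ii) holds by Lemma~\ref{Cells}(b). If $c$ and $c'$ are not $E$-related, then $L(c')$ is outside the $E^N$-class $Z$ of $L(c)$. So $X_Z$ contains $a(L(c))$ but not $a(L(c'))$, and $\nu_E(c) \neq \nu_E(c')$ by Lemma~\ref{Cells}(a).

It remains to rule out the case in which $c \mathrel{E} c'$ and $\nu_E(c) < \nu_E(c')$. Suppose this happens. For $x \in \{c, c'\}^m$ and $j < m$, let $Q_{x,j}$ be the word obtained from $x$ by replacing its $j$th letter with the variable, and let $L_{x,j} = W \circ Q_{x,j}$. If $x, x' \in \{c, c'\}^m$ and $z \in U$, then $L_{x,j}(z)$ and $L_{x',j}(z)$ differ only by exchanging some occurrences of $c$ and $c'$. Hence they lie in the same $E^N$-class. It follows that $\cS(E, L_{x,j})$ does not depend on $x$; call it $\cS_j$. Since $L_{x,j}(x_j) = W(x)$, indiscernibility gives
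\[
\rho_{\cS_j}(a(W(x))) = \nu_E(x_j) \qquad \mbox{for all } x \in \{c, c'\}^m \mbox{ and } j < m.
\]
Let $I_j \in \cC$ be the sublevel set on which $\rho_{\cS_j} \leq \nu_E(c)$. Then $a(W(x)) \in I_j$ if and only if $x_j = c$.

List the subsets of $[D+1]$ as $(S_j : j < m)$. For $i \leq D$, define $x^i \in \{c, c'\}^m$ by letting $x^i_j = c$ exactly when $i \in S_j$. Then $a(W(x^i)) \in I_j$ if and only if $i \in S_j$. So $\cC$ shatters a set of $D+1$ points, contrary to the choice of $D$.
\end{proof}

\section{The matrices $R_n$ have unbounded sign-rank}\label{RankSection}

We will apply Theorem~\ref{OrderedQuotients} with $U = \F_p^k$, taking one equivalence relation for each parallel class of lines. In $\R^k$, the lines in a given direction can be ordered by linear functionals that vanish on that direction. In positive characteristic every choice of orders is complicated, as the next lemma shows. It is a relative of the theorem of Shelah and Simon \cite{ShSi} that adding a linear order to an infinite $\F_2$-vector space always creates the independence property.

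\begin{lemma}\label{NoOrders}
For every $p$ and $D$ there is $k$ such that the following holds. Suppose that for each nonzero $u \in \F_p^k$ we are given $\nu_u: \F_p^k \to \omega$, with $\nu_u(c) = \nu_u(c')$ if and only if $c - c' \in \F_p u$. Then the sublevel sets of the functions $\nu_u$, taken together, shatter a set of size $D+1$.
\end{lemma}
\begin{proof}
Let $k$ be the length given by Theorem~\ref{GR} for the alphabet $\F_p$, with $t = 2$, $m = D+2$ and $r = 4^p$.

Let $P$ be a $2$-parameter word of length $k$, with blocks $q_0, q_1$. Put $u_0(P) = q_0$ and $u_1(P) = q_0 + q_1$. For $\beta \in \{0, 1\}$ and $\alpha \in \F_p$, let $s_\beta(\alpha)$ be the truth value of
\begin{equation}\label{Compare}
\nu_{u_\beta(P)}\bigl(P(\alpha, \alpha+1)\bigr) \leq \nu_{u_\beta(P)}\bigl(P(\alpha, \alpha)\bigr).
\end{equation}
The function $s_1$ is constant, because changing $\alpha$ moves both points in \eqref{Compare} by a multiple of $q_0 + q_1$. The function $s_0$ is not constant. Indeed, $s_0(\alpha)$ says that $g(\alpha+1) \leq g(\alpha)$, where $g(y) = \nu_{q_0}(P(0, y))$. Since $q_1 \notin \F_p q_0$, the function $g$ is injective on $\F_p$. So $s_0$ is true where $g$ is largest, and false where $g$ is smallest.

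Color $P$ by $(s_0, s_1)$. Let $W$ be an indiscernible $(D+2)$-parameter word, with blocks $w_0, \ldots, w_{D+1}$, and from now on let $(s_0, s_1)$ denote the common color. By the previous paragraph, we can fix $\alpha$ with $s_0(\alpha) \neq s_1(\alpha)$. Let $c = W(\alpha, \ldots, \alpha)$. We claim that $\{c + w_j : 1 \leq j \leq D+1\}$ is shattered.

Given $S \subseteq \{1, \ldots, D+1\}$, let $u = w_0 + \sum_{i \in S} w_i$, and let $I_S$ be the sublevel set on which $\nu_u \leq \nu_u(c)$. Fix $1 \leq j \leq D+1$. Let $Q$ be the word of length $D+2$ which has $\lambda_0$ at the positions in $\{0\} \cup (S \setminus \{j\})$, has $\lambda_1$ at position $j$, and has $\alpha$ elsewhere. This is a $2$-parameter word, and $P = W \circ Q$ satisfies
\[
P(\alpha, \alpha) = c, \qquad P(\alpha, \alpha+1) = c + w_j.
\]
Moreover, $u = u_1(P)$ if $j \in S$, and $u = u_0(P)$ if $j \notin S$. So the truth value of ``$c + w_j \in I_S$'' is $s_1(\alpha)$ if $j \in S$, and $s_0(\alpha)$ if $j \notin S$. Therefore $\{j : c + w_j \in I_S\}$ is either equal to $S$ for every $S$, or equal to the complement of $S$ for every $S$. In both cases the claim follows.
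\end{proof}

\begin{definition}
A formula $\phi(x_0, \ldots, x_{t-1})$ of a structure $M$, where each $x_i$ is a tuple of variables, \emph{represents} a relation $R \subseteq Y^t$ if there are maps $a_i: Y \to M^{|x_i|}$ such that, for all $y \in Y^t$,
\[
y \in R \quad \mbox{if and only if} \quad M \models \phi(a_0(y_0), \ldots, a_{t-1}(y_{t-1})).
\]
\end{definition}

The maps $a_i$ are arbitrary. This is a local form of Walsberg's trace definability \cite{Walsberg}.

\begin{theorem}\label{RankOne}
Suppose $M$ is o-minimal and $\phi(x, y)$ is a formula of $M$. Then for every $p$ and all large enough $n$, the formula $\phi$ does not represent the relation $\rank(A - B) \leq 1$ on $\F_p^{n \times n}$.
\end{theorem}
\begin{proof}
Let $\cF$ be the definable family given by $\phi(x, y_0) \wedge \phi(x, y_1) \wedge \phi(x, y_2)$. Let $\cC$ be as in Lemma~\ref{Cells}, let $D$ be its VC dimension, and let $k$ be given by Lemma~\ref{NoOrders}. Put $U = \F_p^k$. For nonzero $u \in U$, let $E_u$ be congruence modulo $\F_p u$. Let $N \geq 2$ be given by Theorem~\ref{OrderedQuotients} for these relations.

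Suppose $n \geq \max(k, N)$ and $\phi$ represents the rank relation by maps $a$ and $b$. We regard an element of $U^N$ as a $k \times N$ matrix, and pad it with zeros to get an element of $\F_p^{n \times n}$. Then the $E_u^N$-class of $B \in U^N$ is $Z = \{B + uv^T : v \in \F_p^N\}$.

Let $e_0, e_1 \in \F_p^N$ be linearly independent. We claim that a matrix $A \in U^N$ lies in $Z$ if and only if each of
\[
A - B, \qquad A - B - ue_0^T, \qquad A - B - ue_1^T
\]
has rank at most $1$. If $A \in Z$ this is clear. Suppose $A \notin Z$ and $\rank(A - B) \leq 1$. Then $A - B = u'v^T$, where $v \neq 0$ and $u' \notin \F_p u$. For some $i < 2$ the vectors $v, e_i$ are linearly independent, and then $u'v^T - ue_i^T$ has rank $2$. This proves the claim.

Thus $Z$ is cut out by $\cF$ along the restriction of $a$ to $U^N$, using the parameters $b(B)$, $b(B + ue_0^T)$ and $b(B + ue_1^T)$. Theorem~\ref{OrderedQuotients} now gives functions $\nu_u = \nu_{E_u}$. By (i), they satisfy the hypothesis of Lemma~\ref{NoOrders}. By (ii), their sublevel sets are all cut out by $\cC$ along a single map, so these sets shatter no set of size $D+1$. This is a contradiction.
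\end{proof}

\begin{proof}[Proof of Theorem~\ref{Main}]
Fix $d$. If $R_n$ has sign-rank at most $d$, then the formula $\sum_{i<d} x_i y_i > 0$ of $(\R, <, +, \cdot)$ represents the relation $\rank(A - B) \leq 1$ on $\F_2^{n \times n}$. By Theorem~\ref{RankOne}, this happens for only finitely many $n$. The second assertion then follows from Theorem~\ref{Margin}.
\end{proof}

\begin{corollary}
The public-coin bounded-error communication complexity of $R_n$ is $O(1)$, while its private-coin unbounded-error communication complexity tends to infinity. That is, $\mathsf{BPP}_0 \not\subseteq \mathsf{UPP}_0$ for total functions.
\end{corollary}
\begin{proof}
For uniformly random $x, y \in \F_2^n$, the bits $x^TAy$ and $x^TBy$ agree with probability $(1 + 2^{-r})/2$, where $r = \rank(A - B)$. This is at least $3/4$ if $r \leq 1$, and at most $5/8$ otherwise. So it suffices to compare these bits for a constant number of public random pairs $(x, y)$. By Paturi and Simon \cite{PS}, the unbounded-error complexity of a sign matrix is within an additive constant of the binary logarithm of its sign-rank.
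\end{proof}

Theorem~\ref{OrderedQuotients} also applies to relations of higher arity. The last paragraph of the next proof is a finite form of the Shelah--Simon theorem mentioned above.

\begin{theorem}\label{Addition}
Suppose $M$ is o-minimal and $\phi(x, y, z)$ is a formula of $M$. Then for every $p$ and all large enough $n$, the formula $\phi$ does not represent the relation $x + y = z$ on $\F_p^n$. In particular, no o-minimal structure trace defines an infinite vector space over a finite field.
\end{theorem}
\begin{proof}
Let $\cF$ be the family of sets of pairs $(x, y)$ defined by $\phi$, with $z$ as the parameter, and let $\cC$ be as in Lemma~\ref{Cells}. The sections $\{y : (x, y) \in I\}$, for $I \in \cC$ and $x \in M^{|x|}$, form a definable family $\cC^*$; let $D$ be its VC dimension. Let $k$ be the length given by Theorem~\ref{GR} for the alphabet $\F_p$, with $t = 1$, $m = D+1$ and $r = 2^p$. Put $V = \F_p^k$ and $U = V \times V$, and let $E$ relate two pairs in $U$ when they have the same sum. Let $N$ be given by Theorem~\ref{OrderedQuotients} for $\cE = \{E\}$.

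Suppose $\phi$ represents addition on $\F_p^n$ for some $n \geq kN$. Then it represents addition on $V^N$, say by maps $a_0, a_1, a_2$. Identify $U^N$ with $V^N \times V^N$, and let $a(x, y) = (a_0(x), a_1(y))$. Each $E^N$-class has the form $\{(x, y) : x + y = z\}$, so it is cut out by $\cF$ along $a$. Let $L$ and $\nu_E$ be given by Theorem~\ref{OrderedQuotients}. We can write $L(x, y) = (L_0(x), L_1(y))$ and $\nu_E(x, y) = \nu(x + y)$, where $\nu: V \to \omega$ is injective. For each $x \in V$, the set
\[
J_x = \{y \in V : \nu(x + y) \leq \nu(x)\}
\]
is a section of a sublevel set of $\nu_E$, so it is cut out by $\cC^*$ along $a_1 \circ L_1$.

Color each $1$-parameter word $P$ of length $k$ over $\F_p$ by the set of those $\alpha \in \F_p$ for which $\nu(P(\alpha+1)) \leq \nu(P(\alpha))$. As $\nu \circ P$ is injective, this set is neither empty nor all of $\F_p$. Let $W$ be an indiscernible $(D+1)$-parameter word, with blocks $w_0, \ldots, w_D$ and common color $T$. If $x = W(\alpha_0, \ldots, \alpha_D)$, then $w_j \in J_x$ if and only if $\alpha_j \in T$. So the sets $J_x$ shatter $\{w_0, \ldots, w_D\}$, contrary to the choice of $D$.
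\end{proof}

Theorem~\ref{Main} rests on two successive applications of Theorem~\ref{GR}, so the lower bound we get grows extremely slowly. By Theorems~\ref{Projection} and~\ref{Margin}, the sign-rank of $R_n$ is $O(n^2)$. We have not been able to close this gap.

\vspace{2mm}
\noindent \textbf{Question.} Is the sign-rank of $R_n$ at least $n^{\varepsilon}$, for some $\varepsilon > 0$ and all large $n$?

\section{A graph with a stable edge relation which embeds in no stable graph}\label{NIPSection}

A structure is \emph{NIP} if all its definable families have finite VC dimension. A formula $\phi(x, y)$ is \emph{stable} if, for some $n$, it does not represent the order on $[n]$. A structure is stable if all its formulas are, and every stable structure is NIP.

In Theorem~\ref{RankOne}, o-minimality cannot be replaced by NIP, or even by stability. This follows from the rank compression used in \cite{GHIS}. Work in an algebraically closed field of characteristic $p$ and infinite transcendence degree, which is stable. Let $P$ be a $2 \times n$ matrix and $Q$ an $n \times 2$ matrix, with all $4n$ entries algebraically independent. For $A, B \in \F_p^{n \times n}$, we have $\det(PAQ - PBQ) = 0$ if and only if $\rank(A - B) \leq 1$.

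Halevi, Kaplan and Shelah \cite[Section 2]{HKS} ask whether every graph with a stable edge relation is an induced subgraph of a stable graph. We show that the answer is negative. The lemma we need is a variant of the composition lemma of Chernikov and Hempel \cite{CH2, CH3}, and it has a short direct proof.

\begin{lemma}\label{Boxes}
Suppose $M$ is NIP, $S$ is a finite nonempty set, and $\psi_s(x_0, \ldots, x_k)$, for $s \in S$, are formulas with no common solution in $M$. Here each $x_t$ is a tuple. Then there are a finite nonempty box $I = I_0 \times \cdots \times I_k$ and a map $\sigma: I \to S$ with the following property: there are no functions $f_t: I \to M^{|x_t|}$, for $t \leq k$, such that each $f_t$ is independent of the $t$th coordinate, and
\[
M \models \psi_{\sigma(i)}(f_0(i), \ldots, f_k(i)) \qquad \mbox{for all } i \in I.
\]
\end{lemma}
\begin{proof}
We use induction on $k$. For $k = 0$, the function $f_0$ must be constant, so we can take $I_0 = S$ and let $\sigma$ be the identity.

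Suppose $k \geq 1$. Given $N$, let $\overline{x}_t = (x_{t,j} : j < N)$ for $t < k$. For $\overline{s} \in S^N$, let $\theta_{\overline{s}}(\overline{x}_0, \ldots, \overline{x}_{k-1})$ be the formula
\[
\exists y \bigwedge_{j < N} \psi_{s_j}(x_{0,j}, \ldots, x_{k-1,j}, y).
\]
Fix values for the $\overline{x}_t$. By the Sauer--Shelah lemma, a family of VC dimension $D$ has at most $(N+1)^D$ traces on a set of size at most $N$. So as $y$ varies, the table of truth values of $\psi_s(x_{0,j}, \ldots, x_{k-1,j}, y)$, for $s \in S$ and $j < N$, has at most $(N+1)^C$ possibilities, where $C$ depends only on the formulas $\psi_s$. Since the $\psi_s$ have no common solution, each table witnesses $\theta_{\overline{s}}$ for at most $(|S|-1)^N$ sequences $\overline{s}$. Choose $N$ with $(N+1)^C (|S|-1)^N < |S|^N$. Then the formulas $\theta_{\overline{s}}$ have no common solution.

Let $\sigma': I' \to S^N$ be given by the inductive hypothesis for the $\theta_{\overline{s}}$. Put $I = I' \times [N]$ and $\sigma(i, j) = \sigma'(i)_j$. If $f_0, \ldots, f_k$ were functions as in the statement for $\sigma$, then $f'_t(i) = (f_t(i, j) : j < N)$, for $t < k$, would be such functions for $\sigma'$, with $f_k(i, 0)$ as the witness for $y$. So $\sigma$ is as required.
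\end{proof}

\begin{theorem}
Let $G$ be the disjoint union of all finite bipartite graphs with no $4$-cycle, one from each isomorphism class. Then the edge relation of $G$ is stable, but $G$ is not an induced subgraph of any NIP graph. In particular it is not an induced subgraph of any stable graph.
\end{theorem}
\begin{proof}
Suppose there were vertices $a_i, b_j$ of $G$, for $i, j < 4$, with $a_i$ adjacent to $b_j$ exactly when $i < j$. Then $a_0, b_2, a_1, b_3$ would be distinct and would form a $4$-cycle. So the edge relation is stable.

Suppose $G$ is an induced subgraph of an NIP graph $H$, and let $k$ be the VC dimension of the family of neighborhoods in $H$. For $s \subseteq [k+1]$, let $\psi_s(x_0, \ldots, x_k)$ say that some vertex is adjacent to $x_t$ for exactly those $t$ which are in $s$. A common solution would give a shattered set of size $k+1$, so there is none. Let $I$ and $\sigma$ be given by Lemma~\ref{Boxes}.

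For $i \in I$ and $t \leq k$, let $\ell_t(i)$ be the tuple $i$ with its $t$th coordinate replaced by a new symbol $*$. Form a bipartite graph whose sides are $I$ and the set of all the $\ell_t(i)$, by joining $i$ to $\ell_t(i)$ for each $t \in \sigma(i)$. Two distinct elements of $I$ have at most one common neighbor, so this graph has no $4$-cycle. Hence it has an induced copy in $H$. Let $f_t(i)$ be the copy of $\ell_t(i)$. Then $f_t$ is independent of the $t$th coordinate, and the copy of $i$ witnesses $\psi_{\sigma(i)}(f_0(i), \ldots, f_k(i))$. This contradicts the choice of $\sigma$.
\end{proof}

\end{document}
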